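# $L^p$ bounds for wave operators and sharp dispersive estimates with large magnetic potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=(-i\nabla-A)^2+V$ on $\mathbb R^n$, $n\ge3$. Suppose that $A$ and $V$ are symbols of orders $-1-\varepsilon$ and $-2-\varepsilon$, of arbitrary size, and that zero is neither an eigenvalue nor a resonance. We prove that the wave operators are bounded on $L^p$ for $1<p<\infty$ and on all inhomogeneous Besov spaces. They are bounded on $L^1$ or $L^\infty$ if and only if the magnetic field vanishes. Both decay exponents are optimal. We obtain pointwise dispersive estimates without loss of derivatives for the magnetic Schrödinger, Klein–Gordon and wave equations in every dimension $n\ge3$. We also prove $L^p$ bounds and dispersive estimates for Dirac operators with large matrix potentials.

## 1. Introduction

Throughout, $n\ge3$ and $0<\varepsilon\le1$. Let $S^\rho$ be the space of smooth scalar or matrix functions with $|\partial^\alpha f|\le C_\alpha\langle x\rangle^{\rho-|\alpha|}$ for all $\alpha$. Consider
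$$H=(-i\nabla-A)^2+V,\qquad A\in S^{-1-\varepsilon},\quad V\in S^{-2-\varepsilon}\quad\text{real}.\tag{1.1}$$
We say that *zero is regular* if $Hu=0$ and $u\in\dot H^1$ imply $u=0$. This is the usual assumption that zero is neither an eigenvalue nor a resonance.

Let $P_c$ be the projection onto the continuous subspace. The wave operators $W_\pm=\operatorname{s-lim}_{t\to\pm\infty}e^{itH}e^{it\Delta}$ satisfy
$$F(H)P_c=W_\pm F(-\Delta)W_\pm^*,\qquad W_\pm^*W_\pm=1.\tag{1.2}$$

**Theorem 1.** *Assume (1.1) and that zero is regular.*

*(a) $W_\pm$ and $W_\pm^*$ are bounded on $L^p$ for $1<p<\infty$, and on $B^s_{p,q}$ for all $s\in\mathbb R$ and $1\le p,q\le\infty$.*

*(b) If the magnetic field $dA$ vanishes, they are bounded on $L^1$ and $L^\infty$. Otherwise none of them is bounded on $L^1$ or on $L^\infty$.*

Thus $\|F(H)P_c\|_{L^p\to L^q}\approx\|F(-\Delta)\|_{L^p\to L^q}$ for $1<p,q<\infty$, uniformly in $F$.

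**Theorem 2.** *Under the same assumptions, for $m>0$ and $t\ne0$,*
$$\|e^{-itH}P_cf\|_\infty\lesssim|t|^{-n/2}\|f\|_1,\tag{1.3}$$
$$\|e^{it\sqrt{H+m^2}}P_cf\|_\infty\lesssim|t|^{-n/2}\|f\|_{B^{(n+2)/2}_{1,1}},\tag{1.4}$$
$$\|e^{it\sqrt H}P_cf\|_\infty\lesssim|t|^{-(n-1)/2}\|f\|_{B^{(n+1)/2}_{1,1}},\tag{1.5}$$
$$\|\langle x\rangle^{-s}e^{it\sqrt{H+m^2}}P_c\langle x\rangle^{-s}\|_{L^2\to L^2}\lesssim\langle t\rangle^{-n/2}\qquad(s>n/2).\tag{1.6}$$

The rates and the numbers of derivatives are those of the free equations.

Next let $\mathcal D_m=-i\alpha\cdot\nabla+m\beta$ be the free Dirac operator, so that $\mathcal D_m^2=m^2-\Delta$. Let $\mathcal D=\mathcal D_m+\mathcal V$ with $\mathcal V(x)$ Hermitian. This includes electromagnetic potentials.

**Theorem 3.** *Let $\mathcal V\in S^{-1-\varepsilon}$ if $m=0$, and $\mathcal V\in S^{-2-\varepsilon}$ if $m>0$. Assume that $\mathcal D$ has no eigenvalues outside $[-m,m]$, and that $\mathcal Du=\pm mu$ has no nonzero solution in $\dot H^1$.*

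*Then the wave operators of $(\mathcal D,\mathcal D_m)$ and their adjoints are bounded on $L^p$ for $1<p<\infty$, and on all $B^s_{p,q}$ if $m>0$. Moreover, $e^{-it\mathcal D}P_c$ obeys the bound (1.4) if $m>0$ and the bound (1.5) if $m=0$.*

Section 8 shows that Theorem 1 fails if $\varepsilon=0$ is allowed for either $A$ or $V$.

### Previous results

For $A=0$, estimate (1.3) goes back to Journé, Soffer and Sogge [JSS], and $L^p$ bounds for wave operators go back to Yajima [Y]. See [FY, BS, CMY] for later work. A first-order perturbation is harder because it does not become small at high energy.

For large magnetic potentials, the main earlier results are the following.

- Erdoğan, Goldberg and Schlag [EGS] proved Strichartz and smoothing estimates for $n\ge3$. They noted that (1.3) was not known for any $A\neq0$.
- Komech and Kopylova [KK] proved $t^{-3/2}$ decay for the Klein–Gordon equation in $\mathbb R^3$ in weighted energy norms. They need weights $s>5/2$ and potentials that are $O(|x|^{-3-\varepsilon})$.
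- Cardoso, Cuevas and Vodev [CCV] proved a high-energy version of (1.5) in $\mathbb R^3$ with a loss of one derivative. They described the loss-free estimate as open even for small smooth $A$, and conjectured it in all dimensions $n\ge3$.
- Beceanu and Kwon [BK] proved (1.3), and related estimates for the wave equation, for $n=3$. Their $A$ has four derivatives and roughly inverse-square decay. Writing $H=-\Delta+U$, they also need zero to be regular for $-\Delta-U$, and they ask whether this is necessary.

For scale-invariant potentials such as the Aharonov–Bohm potential, separation of variables gives dispersive estimates [FFFP] and $L^p$ bounds for planar wave operators [DGZ]. Pointwise decay for three-dimensional Dirac operators is studied in [Bo, DF, G].

To my knowledge, no $L^p$ bound with $p\ne2$ was known for the wave operators of a general class of short-range magnetic fields or Dirac potentials in any dimension $n\ge3$. Nor were (1.3)–(1.5) known for such fields when $n\ge4$. For $n=3$, Theorem 2 lowers the decay of $A$ required in [BK] to the optimal exponent and removes the second spectral condition.

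We assume smooth coefficients. Our theorems therefore do not contain the finite-regularity results of [KK, BK], and they do not reach the minimal regularity conjectured in [CCV]. Some smoothness is necessary for $n\ge4$, even when $A=0$ [GV].

### Method

Wave operators are built from distorted plane waves. We split such a wave into pieces $v(x,\xi)$, each scattered at one dyadic spatial scale. Commuting with translations, rotations and dilations costs no powers of the energy, so the limiting absorption principle controls all the corresponding derivatives of $v$.

An algebraic identity, (4.4) below, then converts the Helmholtz equation in $x$ into an approximate Helmholtz equation *in the spectral variable* $\xi$. This confines the integral kernel to thin plates near $|x|=|y|$. The volume of these plates is exactly what is needed for an $L^1$ bound. No parametrix is used.

The argument borrows ideas from Klainerman's vector fields [Kl], Beals's commutator criterion [Be], module regularity [HMV], and Tataru's dyadic spaces [Ta]. A scaling field on the distorted Fourier side appears, in one dimension, in [DK].

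### Notation

Write $B_r=\{|x|<r\}$ and $D=-i\nabla$. Fix a radial $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. For $\mu\in2^{\mathbb Z}$ put $\varphi_\mu(\xi)=\chi(\xi/\mu)-\chi(2\xi/\mu)$ and $\Pi_\mu=\varphi_\mu(D)$. Put
$$\operatorname{Op}(v)f(x)=(2\pi)^{-n}\int v(x,\xi)\hat f(\xi)\,d\xi .$$
Boundedness of an operator means that the estimate holds for Schwartz functions.

## 2. Resolvent bounds

To treat Schrödinger and Dirac operators together, we allow matrix coefficients that depend on the frequency $\lambda>0$. Let $\mathcal U$ be the space of families
$$U(\lambda)=b(x)\cdot\nabla+c(x)+\lambda\,d(x,\lambda),$$
where $b\in S^{-1-\varepsilon}$, $c\in S^{-2-\varepsilon}$, and each $(\lambda\partial_\lambda)^jd(\cdot,\lambda)$, $j\ge0$, is bounded in $S^{-1-\varepsilon}$ uniformly in $\lambda$. We give $\mathcal U$ the corresponding seminorms. Put $H_*=-\Delta+b\cdot\nabla+c$.

In Sections 2–6, $\mathcal R_0(\lambda)$ is a fixed one of the two boundary values $(-\Delta-\lambda^2\mp i0)^{-1}$.

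For dyadic $R\ge1$ let $\mathcal A_R=\{R\le\langle x\rangle<2R\}$, and define
$$|u|_{\lambda,R}=\langle\lambda R\rangle^{-1/2}\big(\|\nabla u\|_{L^2(\mathcal A_R)}+(\lambda+R^{-1})\|u\|_{L^2(\mathcal A_R)}\big),$$
$$\|u\|_{X_\lambda}=\sup_R|u|_{\lambda,R},\qquad\|f\|_{Y_\lambda}=\sum_RR\langle\lambda R\rangle^{-1/2}\|f\|_{L^2(\mathcal A_R)}.$$
Directly from the definitions, and uniformly in $\lambda$,
$$\|U(\lambda)u\|_{Y_\lambda}\lesssim\sum_RR^{-\varepsilon}|u|_{\lambda,R}\lesssim\|u\|_{X_\lambda}.\tag{2.1}$$

**Lemma 2.1.** *We have $\|\mathcal R_0(\lambda)f\|_{X_\lambda}\lesssim\|f\|_{Y_\lambda}$, uniformly in $\lambda>0$.*

*Proof.* Let $f$ be supported in $B_{R'}$ and let $u=\mathcal R_0(\lambda)f$. It suffices to show, for all $R,R'>0$, that
$$\langle\lambda R\rangle^{-1/2}\big(\|\nabla u\|_{L^2(B_R)}+(\lambda+R^{-1})\|u\|_{L^2(B_R)}\big)\lesssim R'\langle\lambda R'\rangle^{-1/2}\|f\|_2.$$
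By scaling we may take $\lambda=1$. For $R,R'\ge1$ this is the Agmon–Hörmander estimate [Hö, §14.3].

Let $R'\le1\le R$. The kernel of $\mathcal R_0(1)$ and its gradient are $O(|z|^{1-n}+|z|^{(1-n)/2})$. By the Hardy–Littlewood–Sobolev and Minkowski inequalities, the left side is $\lesssim\|f\|_{2n/(n+2)}\lesssim R'\|f\|_2$.

The case $R\le1$ follows from the case $R=1$, since $R^{-1}\|u\|_{L^2(B_R)}\lesssim\|u\|_{H^1(B_1)}$ by Sobolev's inequality. ∎

**Lemma 2.2.** *Suppose $H_*$ is injective on $\dot H^1$, and let $0\le\theta<(n-2)/2$. For compactly supported $w\in H^2$,*
$$\|\langle x\rangle^{-\theta}\nabla w\|_2+\|\langle x\rangle^{-1-\theta}w\|_2\lesssim\|\langle x\rangle^{1-\theta}H_*w\|_2 .$$

*Proof.* By the Hardy and Rellich theorems, $U_*=b\cdot\nabla+c$ is compact from $\dot H^1$ to $\dot H^{-1}$. Hence $H_*$ is invertible between these spaces. Together with Hardy's inequality, this gives the bound for $H_*^{-1}$ when $\theta=0$.

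Let $G=(-\Delta)^{-1}$. For $g$ supported in $\mathcal A_{R'}$, the explicit kernel of $G$ gives
$$\|\nabla Gg\|_{L^2(\mathcal A_R)}+R^{-1}\|Gg\|_{L^2(\mathcal A_R)}\lesssim\min(R/R',R'/R)^{(n-2)/2}R'\|g\|_2.$$
Here we use Young's inequality if $R\approx R'$ and Cauchy–Schwarz otherwise. By Schur's test, $G$ satisfies the asserted bound for every $\theta$ in the stated range.

Consequently $U_*G$ improves the weight $\langle x\rangle^{1-\theta}$ to $\langle x\rangle^{1-\max(\theta-\varepsilon,0)}$. Choose $M$ with $M\varepsilon\ge\theta$. The lemma follows from the identity
$$H_*^{-1}=\sum_{j<M}G(-U_*G)^j+H_*^{-1}(-U_*G)^M.\qquad∎$$

Call $U\in\mathcal U$ *stable* if $1+\mathcal R_0(\lambda)U(\lambda)$ is invertible on $X_\lambda$, with inverse bounded uniformly in $\lambda>0$. We call that bound the *stability constant*, and put
$$\mathcal R_U=(1+\mathcal R_0U)^{-1}\mathcal R_0 .$$
Small elements of $\mathcal U$ are stable, by a Neumann series. A fixed dilation preserves stability.

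Let $\sigma=(1+\varepsilon)/2$. Let $H^{1,-\sigma}$ be the weighted Sobolev space with norm
$$\|u\|_{(\lambda)}=\|\langle x\rangle^{-\sigma}\nabla u\|_2+\lambda\|\langle x\rangle^{-\sigma}u\|_2.$$

**Proposition 2.3.** *$U$ is stable if the following two conditions hold.*

*(H1) For each $\lambda_0>0$, the operator $1+\mathcal R_0(\lambda)U(\lambda)$ has an inverse on $H^{1,-\sigma}$ that is bounded in $\|\cdot\|_{(\lambda)}$ uniformly for $\lambda\ge\lambda_0$.*

*(H2) $H_*$ is injective on $\dot H^1$.*

*Proof.* For $\lambda\ge\lambda_0$ we have $\|g\|_{(\lambda)}\lesssim\lambda^{1/2}\|g\|_{X_\lambda}$. By (2.1) we also have $\|Uu\|_{Y_\lambda}\lesssim\lambda^{-1/2}\|u\|_{(\lambda)}$. So the solution of $u=g-\mathcal R_0Uu$ given by (H1) satisfies $\|u\|_{X_\lambda}\lesssim\|g\|_{X_\lambda}$.

Since $(1+\mathcal R_0U)^{-1}=1-\mathcal R_UU$, it remains to bound $u=\mathcal R_Uf\in X_\lambda$ uniformly for small $\lambda$. We have $u=\mathcal R_0(f-Uu)$. Absorbing the terms of (2.1) with large $R$ gives
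$$\|u\|_{X_\lambda}\lesssim\|f\|_{Y_\lambda}+\|u\|_{H^1(B)}$$
for a fixed ball $B$.

The function $w=\chi(\lambda x)u$ is supported in $B_{2/\lambda}$ and satisfies
$$|H_*w|\lesssim|f|+\lambda\big(|\nabla u|+\langle x\rangle^{-1}|u|\big).$$
Lemma 2.2 with $\theta=1/4$ gives $\|u\|_{H^1(B)}\lesssim\|f\|_{Y_\lambda}+\lambda^{1/4}\|u\|_{X_\lambda}$. For small $\lambda$ the last term can be absorbed. ∎

## 3. Commuting with the similarity group

We now consider matrix functions $v(x,\xi)$ on $\mathbb R^n\times(\mathbb R^n\setminus0)$. The operators $U$, $\mathcal R_0$ and $\mathcal R_U$ act in $x$, with $\lambda=|\xi|$.

Put $\square=\Delta_x+|\xi|^2$ and $\Omega^x_{jl}=x_j\partial_{x_l}-x_l\partial_{x_j}$, and define $\Omega^\xi_{jl}$ in the same way. Let $\Gamma$ denote any of the operators
$$T_j=\partial_{x_j}-i\xi_j,\qquad J_{jl}=\Omega^x_{jl}+\Omega^\xi_{jl},\qquad E=x\cdot\partial_x-\xi\cdot\partial_\xi ,$$
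and let $\Gamma^I$ denote a product of $|I|$ of them. Each $\Gamma$ annihilates the plane wave $e_\infty=e^{ix\cdot\xi}\,\mathrm{Id}$, and
$$\square\Gamma=(\Gamma+c_\Gamma)\square,\qquad[\Gamma,U]\in\mathcal U,\tag{3.1}$$
where $c_E=2$ and $c_\Gamma=0$ otherwise. With $\Theta_l=\partial_{\xi_l}-ix_l$ we have
$$|\xi|^2\Theta_l=\xi_l(x\cdot T-E)+\sum_j\xi_j\,(J_{jl}-x_jT_l+x_lT_j).\tag{3.2}$$
On the amplitude $e^{-ix\cdot\xi}v$, the operators $T$ and $\Theta$ act as $\partial_x$ and $\partial_\xi$. So the $\Gamma^I$ locally control all derivatives.

Define
$$\|v\|_N=\sup_\xi\sum_{|I|\le N}\langle\xi\rangle^{-1/2}\|\Gamma^Iv(\cdot,\xi)\|_{X_{|\xi|}},\qquad|f|_N=\sup_\xi\sum_{|I|\le N}\langle\xi\rangle^{-1}\|\Gamma^If(\cdot,\xi)\|_{L^2} .$$
A *source* is a smooth $f(x,\xi)$ that vanishes for $|x|\ge4$ and has all $|f|_N$ finite.

In this section and the next, constants depend on $U$ only through its stability constant and finitely many of its seminorms.

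**Proposition 3.1.** *If $U$ is stable and $f$ is a source, then $v=\mathcal R_Uf$ is smooth and $\|v\|_N\le C_N|f|_N$.*

*Proof.* For a similarity $gx=rOx+z$, with $r>0$ and $O\in SO(n)$, put
$$\pi_gv(x,\xi)=e^{-iz\cdot O\xi/r}\,v(gx,O\xi/r).$$
On amplitudes this is the pullback by $(x,\xi)\mapsto(gx,O\xi/r)$. It is therefore a group action, and its generators are the $\Gamma$.

Fix $\xi$ and let $\lambda=|\xi|$. By the covariance of $\mathcal R_0$, the following identity holds in $X_\lambda$:
$$\big(1+\mathcal R_0(\lambda)U_g(\lambda)\big)\,\pi_gv(\cdot,\xi)=r^2\mathcal R_0(\lambda)\,\pi_gf(\cdot,\xi),$$
where
$$U_g(\lambda)=r\,(O^{-1}b)(gx)\cdot\nabla+r^2c(gx)+r\lambda\,d(gx,\lambda/r).$$

By the symbol bounds and (2.1), the map $g\mapsto U_g(\lambda)\in\mathcal L(X_\lambda,Y_\lambda)$ is smooth near the identity, with derivatives bounded uniformly in $\lambda$. By stability, the same holds for $g\mapsto(1+\mathcal R_0U_g)^{-1}$.

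Thus $g\mapsto\pi_gv(\cdot,\xi)\in X_\lambda$ is smooth. The group contains all translations of $x$ and acts transitively on $\xi$, so $v$ is smooth. Differentiating at the identity gives, for $|I|\le N$,
$$\|\Gamma^Iv\|_{X_\lambda}\lesssim\sum_{|I'|\le N}\|\Gamma^{I'}f\|_{Y_\lambda}\lesssim\langle\lambda\rangle^{1/2}|f|_N.\qquad∎$$

## 4. The kernel of one scattered wave

For $k\ge0$ and dyadic $\mu$, put
$$\omega_{k,\mu}(x)=\frac1\mu+\frac{|x|}{\langle2^k\mu\rangle},\qquad\gamma_\mu(x)=\min\big(1,\mu+\langle x\rangle^{-1}\big),$$
$$\Phi_{k,\mu}(x,y)=\frac{\mu}{\omega_{k,\mu}(x)^{n-1}}\Big(1+\mu\big||x|-|y|\big|+\frac{|x-y|}{\omega_{k,\mu}(x)}\Big)^{-N}.$$
The exponent $N$ is arbitrarily large and is suppressed from the notation. As a function of $y$, this is an $L^1$-normalized bump on a spherical plate of thickness $1/\mu$ and width $\omega_{k,\mu}(x)$.

**Proposition 4.1.** *Let $U$ be stable, let $f$ be a source, and let $v=\mathcal R_Uf$. For all $I$ and $N$ there are $C$ and $N'$ such that, for every $\mu$, the kernel $K$ of $\operatorname{Op}(\Gamma^Iv)\Pi_\mu$ satisfies*
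$$|K(x,y)|\le C|f|_{N'}\,\gamma_\mu(x)^{1/2}\,\Phi_{0,\mu}(x,y).$$

*Proof.* All bounds below are linear in some $|f|_{N'}$, and we omit this factor. Put
$$\ell=(|\xi|^2+\langle x\rangle^{-2})^{1/2},\qquad q=\langle x\rangle\ell,\qquad Z_j=\ell^{-1}\partial_{x_j},\qquad L_{jl}=\langle\xi\rangle^{-1}\Omega^\xi_{jl}.$$
Let $\Sigma$ be the class of matrix symbols with $|\partial_x^\alpha\partial_\xi^\beta\phi|\lesssim\langle x\rangle^{-|\alpha|}|\xi|^{-|\beta|}$. Every bounded product of real powers of $\langle x\rangle$, $|\xi|$, $\langle\xi\rangle$ and $\ell$ lies in $\Sigma$. Examples are $1/q$, $\langle\xi\rangle/q$ and $|\xi|/\ell$.

Let $\mathfrak A$ be the algebra generated by $\Sigma$ and the operators $Z,\Gamma,L$. The commutator of one of these operators with a symbol is a symbol. The commutator of two of them is a $\Sigma$-linear combination of $1,Z,\Gamma,L$. Hence $\mathfrak A$ is spanned over $\Sigma$ by the operators $\ell^{-|\alpha|}\partial_x^\alpha\Gamma^IL^{I'}$. Put
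$$\tilde f=\langle\xi\rangle^{-1}f,\qquad\mathcal F=\mathfrak Av+\mathfrak A\tilde f .$$

**Step 1. Every $w\in\mathcal F$ satisfies**
$$\|w(\cdot,\xi)\|^2_{L^2(\mathcal A_R)}\lesssim R^2\langle\xi\rangle/\langle R\xi\rangle.\tag{4.1}$$

We have $\partial_x=T+i\xi$ and $L=\langle\xi\rangle^{-1}(J-\Omega^x)$. So $Lf$ is a source, with $|Lf|_N\lesssim|f|_{N+1}$. Since $\ell\approx\langle\xi\rangle$ on $B_4$, this gives (4.1) on $\mathfrak A\tilde f$.

The operator $L$ commutes with $\mathcal R_U$, because $\mathcal R_U$ depends on $\xi$ only through $|\xi|$. So Proposition 3.1 gives (4.1) for $\ell^{-|\alpha|}\partial_x^\alpha u$ whenever $u=\Gamma^IL^{I'}v$ and $|\alpha|\le1$.

For higher $\alpha$ we use induction, simultaneously for all $I,I'$. By (3.1) and the equation $\square v=Uv-f$, the function $\Delta_xu$ is a sum of three kinds of terms: $-|\xi|^2u$, a source, and finitely many $U'u'$ with $U'\in\mathcal U$ and $u'$ of the same form as $u$. Also $\ell^{-2}U'\in\Sigma+\sum_j\Sigma Z_j$.

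Hence $\ell^{-|\alpha|-2}\partial_x^\alpha\Delta_xu$ satisfies (4.1) once the claim is known up to order $|\alpha|+1$. The claim at order $|\alpha|+2$ then follows from the interior estimate
$$\|\nabla^2\psi\|_{L^2(\mathcal A_R)}\lesssim\|\Delta\psi\|_{L^2(\mathcal A_R')}+R^{-2}\|\psi\|_{L^2(\mathcal A_R')},\qquad\psi=\partial_x^\alpha u,$$
where $\mathcal A'_R$ is the union of $\mathcal A_R$ and its neighbours.

**Step 2. The operator $\mathcal T=\langle x\rangle\ell^{-1}\square$ preserves $\mathcal F$.**

Since $\langle x\rangle\ell^{-1}U\in\mathfrak A$ and $f$ has bounded $x$-support, we have $\mathcal Tv\in\mathcal F$. Since $\square=T\cdot T+2i\xi\cdot T$, we also have $\mathcal T\tilde f\in\mathcal F$.

Next we commute $\mathcal T$ with the generators of $\mathfrak A$. We have $[\mathcal T,L]=0$, and $[\mathcal T,\Gamma]\in\Sigma\mathcal T$ by (3.1). For $\phi\in\Sigma$,
$$[\mathcal T,\phi]=2\langle x\rangle\nabla_x\phi\cdot Z+\langle x\rangle\ell^{-1}\Delta_x\phi\in\mathfrak A.$$
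Finally,
$$[\mathcal T,Z_j]=\langle x\rangle\ell^{-1}\big(2(\nabla_x\ell^{-1})\cdot\nabla_x+(\Delta_x\ell^{-1})\big)\partial_{x_j}-\ell^{-1}\big(\partial_{x_j}(\langle x\rangle\ell^{-1})\big)\square\in\mathfrak A.$$
Thus $\mathcal T\mathfrak A\subset\mathfrak A\mathcal T+\mathfrak A$, which proves the claim.

**Step 3. The following two operators preserve $\mathcal F$:**
$$\langle x\rangle^{-1}|\xi|\,\Theta_l,\tag{4.2}$$
$$q^{-1}|\xi|^2(\Delta_\xi+|x|^2).\tag{4.3}$$

The first lies in $\mathfrak A$ by (3.2). For the second, recall that
$$|x|^2\Delta_x=(x\cdot\partial_x)^2+(n-2)\,x\cdot\partial_x+\sum_{j<l}(\Omega^x_{jl})^2.$$
Subtracting this from the same formula in $\xi$, and factoring the differences of squares, gives
$$|\xi|^2(\Delta_\xi+|x|^2)=|x|^2\square-(2x\cdot\partial_x-E+n-2)E+\sum_{j<l}(2\Omega^\xi_{jl}-J_{jl})J_{jl}.\tag{4.4}$$
Now
$$q^{-1}|x|^2\square=\frac{|x|^2}{\langle x\rangle^2}\mathcal T,\qquad q^{-1}x\cdot\partial_x=\frac{x}{\langle x\rangle}\cdot Z,\qquad q^{-1}\Omega^\xi=\frac{\langle\xi\rangle}qL.$$
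So (4.3) preserves $\mathcal F$ by Step 2.

**Step 4. A bound at each fixed $x$.**

Let $\mathcal F_\mu$ be the set of elements of $\mathcal F$ supported in $\mu/2\le|\xi|\le2\mu$. It contains $\varphi_\mu\Gamma^Iv$. From now on, symbols may depend on $\mu$ but are bounded in $\Sigma$ uniformly in $\mu$. Put $q_\mu=(1+\mu^2\langle x\rangle^2)^{1/2}$ and $\omega=\omega_{0,\mu}$.

Consider finite sums $G$ of functions of the form
$$x\mapsto\int\langle w_1(x,\xi),w_2(x,\xi)\rangle\,d\xi,\qquad w_1,w_2\in\mathcal F_\mu.$$
This class is closed under $\partial_x$, $\Omega^x$ and $x\cdot\partial_x$. Indeed, after integration by parts in $\xi$, these operators act on the $w_i$ as $T$, $J$ and $E$, up to a constant multiple of $G$.

By (4.1), $\|G\|_{L^1(\mathcal A_R)}\lesssim\mu^nR^2\langle\mu\rangle/\langle R\mu\rangle$. Each $\langle x\rangle\partial_{x_j}$ is an $S^0$-linear combination of these vector fields, so $R^{|\alpha|}\partial^\alpha G$ obeys the same bound. The embedding $W^{n,1}\subset L^\infty$ on rescaled annuli now gives, for $w\in\mathcal F_\mu$,
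$$\int|w(x,\xi)|^2d\xi\lesssim\mu^n\langle x\rangle^{2-n}\langle\mu\rangle/q_\mu\lesssim\gamma_\mu(x)\,\mu\,\omega(x)^{1-n}.\tag{4.5}$$
To check the last inequality for $\mu\ge1$, use $\omega\approx\langle x\rangle/\mu$ and $q_\mu\approx\mu\langle x\rangle$. For $\mu\le1$, use $\omega\approx q_\mu/\mu$ and $(q_\mu/\langle x\rangle)^{n-2}\lesssim\gamma_\mu$.

**Step 5. Localization of the kernel.**

For $w\in\mathcal F_\mu$, the kernel of $\operatorname{Op}(w)$ is $(2\pi)^{-n}\int w(x,\xi)e^{-iy\cdot\xi}d\xi$. The class of these kernels is closed under $\mu^{-1}\partial_y$ and $\langle\mu\rangle^{-1}\Omega^y$.

Apply Sobolev's inequality in $y$ with these vector fields. If $|y|\le2\langle\mu\rangle/\mu$, use the ball of radius $1/\mu$ about $y$. Otherwise use the polar box about $y$ of radial size $1/\mu$ and angular size $1/\langle\mu\rangle$. In both cases the volume is comparable to $\mu^{-1}\omega(y)^{n-1}$. By (4.5) and Plancherel's theorem, every kernel $K$ in the class satisfies
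$$|K(x,y)|\lesssim\gamma_\mu(x)^{1/2}\,\mu\,\big(\omega(x)\omega(y)\big)^{(1-n)/2}.\tag{4.6}$$

By (4.2) and (4.3), the class is also closed under multiplication by $\mu(x_l-y_l)/\langle x\rangle$ and by $\mu^2(|x|^2-|y|^2)/q_\mu$. So (4.6) improves by any power of $\Xi^{-1}$, where
$$\Xi=1+\frac{\mu|x-y|}{\langle x\rangle}+\frac{\mu^2\big||x|^2-|y|^2\big|}{q_\mu}.$$

We claim that $\mu\big||x|-|y|\big|\lesssim\Xi$. For $|x|\le1$ this follows from the second term of $\Xi$. If $|x|\ge1$ and $\mu\big||x|-|y|\big|\ge1$, then $\mu(|x|+|y|)\gtrsim q_\mu$, and it follows from the third term.

Also $|x-y|/\omega(x)\lesssim\Xi$. For $\mu\ge1$ this follows from the second term. For $\mu\le1$ it follows from $|x-y|\le2|x|+\big||x|-|y|\big|$.

Finally, $\omega(x)/\omega(y)\le1+\mu\big||x|-|y|\big|$. These three inequalities turn the improved form of (4.6) into the stated bound. ∎

## 5. Summation over spatial scales

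Put $\tau=\varepsilon/2$.

**Theorem 5.1.** *Let $U$ be stable. There is a smooth solution $e=e_\infty+\sum_{k\ge0}v_k$ of $\square e=Ue$ with the following property. For every $I$ and $N$, the kernel $K_{k,\mu}$ of $\operatorname{Op}(\Gamma^Iv_k)\Pi_\mu$ satisfies*
$$|K_{k,\mu}(x,y)|\lesssim2^{-\tau k}\,\gamma_\mu(x)^\tau\,\Phi_{k,\mu}(x,y),\tag{5.1}$$
*uniformly in $k$ and $\mu$.*

*Proof.* **Truncation.** Let $k_0\ge1$ be large. Put $\zeta_k=1$ for $k<k_0$ and $\zeta_k=1-\chi(2^{-k}x)$ for $k\ge k_0$. Define
$$U_k=U\circ\zeta_k,\qquad Q_k=U_k-U_{k+1},\qquad\delta_kv(x,\xi)=v(2^kx,2^{-k}\xi).$$
The rescaled operators are $\tilde U_k=4^k\delta_kU_k\delta_k^{-1}$ and $\tilde Q_k=4^k\delta_kQ_k\delta_k^{-1}$.

For $k\ge k_0$, the coefficients of $\tilde U_k$ vanish on $B_1$. So every seminorm of $\tilde U_k$ is $O(2^{-\varepsilon k})$, and for $k_0$ large these operators are uniformly stable. The finitely many remaining $\tilde U_k$ are dilates of $U$, and so are stable too. The coefficients of $\tilde Q_k$ are supported in $B_4$, and its seminorms are $O(2^{-\varepsilon k})$.

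Define $\mathcal S_kv=-\mathcal R_{U_k}Q_kv$, so that $\delta_k\mathcal S_kv=-\mathcal R_{\tilde U_k}\tilde Q_k\delta_kv$. Introduce the local norms
$$[v]_N=\sup_\xi\sum_{|I|\le N}\Big(\|\Gamma^Iv\|_{L^2(B_4)}+\langle\xi\rangle^{-1}\|\nabla_x\Gamma^Iv\|_{L^2(B_4)}\Big).$$
Then $[v]_N\lesssim\|v\|_N$ and $|\tilde Q_kv|_N\lesssim2^{-\varepsilon k}[v]_N$. By Proposition 3.1,
$$\|\delta_k\mathcal S_kv\|_N\le C_N2^{-\varepsilon k}[\delta_kv]_N.\tag{5.2}$$

**Changing scale.** For $k\le j$ we have two estimates:
$$[\delta_kv]_N\le2^{(j-k)n/2}[\delta_jv]_N,\qquad[\delta_kv]_N\le C_N[\delta_jv]_{N+n}.\tag{5.3}$$
To prove them, let $h=2^{k-j}\le1$. The substitution $(x,\xi)\mapsto(hx,\xi/h)$ commutes with $J$ and $E$, and each $T$ produces a factor $h$. Also $h\langle\xi\rangle^{-1}\le\langle\xi/h\rangle^{-1}$. The first estimate is now a change of variables. The second follows from Sobolev's inequality on $B_4$, applied to $e^{-ix\cdot\xi}\Gamma^I\delta_jv$ and its gradient.

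**Multiple scattering.** For a finite set $F=\{j_1<\dots<j_r\}$, put $\mathcal S_F=\mathcal S_{j_1}\cdots\mathcal S_{j_r}$. Fix an integer $M\ge n/\varepsilon$.

We estimate $\mathcal S_Fe_\infty$ by alternating (5.2) with changes of scale. We use the second estimate in (5.3) for the $\min(M,r-1)$ changes involving the largest scales, and the first estimate for all the others. At most $nM$ derivatives are lost, whatever the value of $r$. If the first estimate is used at all, its total cost is at most
$$2^{nj_{r-M}/2}\le\prod_{i>r-M}2^{\varepsilon j_i/2}.$$
Hence, with $C_N'$ independent of $F$,
$$\|\delta_{j_1}\mathcal S_Fe_\infty\|_N\le\prod_{j\in F}C'_N2^{-\varepsilon j/2}.$$
The sum of the right side over all $F$ is at most $\prod_j(1+C'_N2^{-\varepsilon j/2})<\infty$.

We may therefore define
$$v_k=\sum_{\min F=k}\mathcal S_Fe_\infty,\qquad e_k=e_\infty+\sum_{j\ge k}v_j,\qquad e=e_0 .$$
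By (5.3) these series converge in $C^\infty$, and $[\delta_ke_{k+1}]_N\le C_N$ uniformly in $k$. By construction $v_k=\mathcal S_ke_{k+1}$, which can be written as
$$v_k=-\mathcal R_0\,(U_ke_k-U_{k+1}e_{k+1}).\tag{5.4}$$
Apply $\square$ and sum over $k$. The sum telescopes, and $U_k$ vanishes on any given compact set when $k$ is large. Hence $\square e=Ue$.

**The kernel bound.** We have $\delta_kv_k=\mathcal R_{\tilde U_k}f_k$, where $f_k=-\tilde Q_k\delta_ke_{k+1}$ satisfies $|f_k|_N\lesssim2^{-\varepsilon k}$. Apply Proposition 4.1 at frequency $2^k\mu$ and undo the dilation. This gives
$$|K_{k,\mu}|\lesssim2^{-\varepsilon k}\,\gamma_{2^k\mu}(2^{-k}x)^{1/2}\,\Phi_{k,\mu}.$$
Since $\gamma_{2^k\mu}(2^{-k}x)\le\min(1,2^k\gamma_\mu(x))$ and $\tau\le1/2$, estimate (5.1) follows. ∎

## 6. Mapping properties

We also allow $k=\infty$, with $\omega_{\infty,\mu}=1/\mu$. Then $\Phi_{\infty,\mu}$ dominates the kernel of $\Pi_\mu$.

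A sphere meets a ball of radius $r$ in a set of area $O(r^{n-1})$. Use this in polar coordinates, together with a dyadic decomposition in $|x-y|/\omega$, where $\omega=\omega_{k,\mu}(x)$. For all $z\in\mathbb R^n$ and $r>0$ we obtain
$$\int\Phi_{k,\mu}\,dy\lesssim1,\qquad\int_{|y-z|<r}\Phi_{k,\mu}\,dy\lesssim\Big(\frac r\omega\Big)^{n-1},\qquad\int_{|y-x|>r}\Phi_{k,\mu}\,dy\lesssim\frac\omega r.\tag{6.1}$$

The ratio $\omega_{k,\mu}(x)/\omega_{k,\mu}(y)$ and its inverse are at most $1+\mu\big||x|-|y|\big|$. Since $N$ is arbitrary, (5.1) also holds with $\Phi_{k,\mu}(y,x)$ in place of $\Phi_{k,\mu}(x,y)$. Schur's test and Fourier inversion then give
$$\|\operatorname{Op}(\Gamma^Ie)\Pi_\mu\|_{L^p\to L^p}\lesssim1\qquad(1\le p\le\infty),\tag{6.2}$$
$$|\Gamma^I(e-e_\infty)(x,\xi)|\lesssim\min\big(1,|\xi|+\langle x\rangle^{-1}\big)^\tau.\tag{6.3}$$

Put $\mathcal W=\operatorname{Op}(e)$ and $a=e^{-ix\cdot\xi}e$.

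**Lemma 6.1.** *Assume (H1) and (H2). There is a function $a_0(x)$, bounded with all its derivatives, such that $|a(x,\xi)-a_0(x)|\lesssim|\xi|^{\tau/4}$ and $|a_0(x)-1|\lesssim\langle x\rangle^{-\tau}$.*

*Proof.* Let $r\ge1$ and $|\xi|,|\xi'|\le r^{-2}$, and put $w=e(\cdot,\xi)-e(\cdot,\xi')$. From $H_*e=(\lambda^2-\lambda d)e$ and (6.3),
$$|H_*w|\lesssim r^{-1}\langle x\rangle^{-2}\ \text{ on }B_{4r},\qquad|w|\lesssim r^{-\tau}\ \text{ on }B_{4r}\setminus B_{r/2}.$$
Let $B$ be the ball of radius $\langle x\rangle/8$ about $x$. Rescaled interior elliptic estimates give
$$|w(x)|+\langle x\rangle|\nabla w(x)|\lesssim\langle x\rangle^{-n/2}\|w\|_{L^2(B)}+\langle x\rangle^2\|H_*w\|_{L^\infty(B)}.\tag{6.4}$$
So $|\nabla w|\lesssim r^{-1-\tau}$ on $B_{2r}\setminus B_r$. Consequently
$$|H_*(\chi(x/r)w)|\lesssim r^{-\tau}\langle x\rangle^{-2}\mathbf 1_{B_{2r}}.$$

Lemma 2.2 with $\theta=(n-2-\tau)/2$ yields $\|\langle x\rangle^{-n/2}w\|_{L^2(B_r)}\lesssim r^{-\tau/2}$. By (6.4), $|w|\lesssim r^{-\tau/2}$ on $B_{r/2}$.

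Thus $|a(x,\xi)-a(x,\xi')|\lesssim r^{-\tau/2}$ on $B_{r/2}$. Outside $B_{r/2}$ the same bound follows from (6.3). So $a_0=\lim_{\xi\to0}a$ exists, with the stated rate. Its other properties follow from (6.3). ∎

**Theorem 6.2.** *Assume (H1) and (H2). Then $\mathcal W$ and $\mathcal W^*$ are bounded on $L^p$ for $1<p<\infty$, and on all $B^s_{p,q}$. Each $\partial^\alpha\mathcal W\chi(D)$ is bounded on $L^p$ for $1\le p\le\infty$.*

*Proof.* **Low frequencies.** Let $\mu\le1$. Since $\Phi_{k,\mu}\le\mu^n$,
$$\int\gamma_\mu(x)^\tau\Phi_{k,\mu}(x,y)\,dx\lesssim\mu^\tau+\mu^n\int_{|x|\le1/\mu}\langle x\rangle^{-\tau}dx\lesssim\mu^\tau.$$
As $\partial_x=T+i\xi$, the operator $\partial^\alpha(\mathcal W-1)\Pi_\mu$ has norm $O(\mu^\tau)$ on $L^1$. This is summable over $\mu\le1$.

For $L^\infty$, consider the kernel $\tilde K$ of $(\mathcal W-a_0)\Pi_\mu$. If $|x|\ge1/\mu$, then (5.1) and Lemma 6.1 give $\|\tilde K(x,\cdot)\|_1\lesssim\mu^\tau$. If $|x|\le1/\mu$, they give
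$$|\tilde K(x,y)|\lesssim\mu^n\min\big(\mu^{\tau/4},\langle\mu y\rangle^{-N}\big).$$
So $(\mathcal W-a_0)\Pi_\mu$ has norm $O(\mu^{\tau/8})$ on $L^\infty$.

By (6.2), its norm from $L^\infty$ to $W^{2M,\infty}$ is $O(1)$ for every $M$. By interpolation of derivatives, its norm from $L^\infty$ to $W^{M,\infty}$ is $O(\mu^{\tau/16})$. Sum over $\mu\le1$ and add $a_0\chi(D)$. Interpolating between $L^1$ and $L^\infty$ proves the last assertion of the theorem.

**Besov spaces.** Put $\Pi_1^\circ=\chi(D)$ and $\Pi^\circ_\mu=\Pi_\mu$ for $\mu\ge2$. We claim that, for $1\le p\le\infty$ and every $M$,
$$\|\Pi^\circ_\nu\mathcal W\Pi^\circ_\mu\|_{L^p\to L^p}\lesssim\max(\mu,\nu)^{-M}\qquad\text{if }\nu/\mu\notin[1/4,4].\tag{6.5}$$
For $\mu=1$ this follows from the low-frequency bounds.

For $\mu\ge2$, consider
$$F(z)=\big\langle e^{z\cdot\nabla}\,\Pi^\circ_\nu\mathcal W\Pi_\mu\,e^{-z\cdot\nabla}f,\;g\big\rangle .$$
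Applying $\partial_z^\alpha$ replaces $\mathcal W$ by $\operatorname{Op}(T^\alpha e)$. So $|\partial^\alpha F|\lesssim\|f\|_p\|g\|_{p'}$ by (6.2). The Fourier transform of $F$ is supported at distance at least $\max(\mu,\nu)/4$ from the origin. Hence $\|F\|_\infty\lesssim\max(\mu,\nu)^{-2M}\|\Delta^MF\|_\infty$, which proves (6.5).

Estimates (6.2) and (6.5) and the low-frequency bound give boundedness of $\mathcal W$ on $B^s_{p,q}$. Their adjoints give boundedness of $\mathcal W^*$.

**Lebesgue spaces.** Let $1<p<\infty$. By (6.5), the terms of $\mathcal W-1$ whose input and output frequencies are not comparable are summable in norm. By the Littlewood–Paley inequalities and (5.1), it therefore suffices to prove
$$\Big\|\Big(\sum_{\mu\ge2}|\Phi_{k,\mu}f_\mu|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_{\mu\ge2}|f_\mu|^2\Big)^{1/2}\Big\|_p\tag{6.6}$$
uniformly in $k<\infty$. Here $\Phi_{k,\mu}$ also denotes the operator with that kernel. By dilation we may take $k=0$.

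Consider the metric
$$\varrho(x,y)=\big||x|-|y|\big|+\Big|\frac x{\langle x\rangle}-\frac y{\langle y\rangle}\Big|\approx\big||x|-|y|\big|+\frac{|x-y|}{\langle x\rangle}.$$
Its ball of radius $r$ about $x$ has volume comparable to $r\min(1,r)^{n-1}(\langle x\rangle+r)^{n-1}$. So Lebesgue measure is doubling for $\varrho$, and the associated maximal operator $\mathcal M$ is bounded on every Lebesgue space with exponent greater than $1$ [St, Ch. I].

For $\mu\ge1$ we have $\Phi_{0,\mu}\approx\mu^n\langle x\rangle^{1-n}(1+\mu\varrho)^{-N}$. Hence these operators and their transposes are dominated by $\mathcal M$. For $g\ge0$, Cauchy–Schwarz gives
$$\int\sum_\mu|\Phi_{0,\mu}f_\mu|^2\,g\lesssim\int\sum_\mu\Phi_{0,\mu}(|f_\mu|^2)\,g\lesssim\int\sum_\mu|f_\mu|^2\,\mathcal Mg .$$
This proves (6.6) for $2\le p<\infty$. The same argument applies to the transposes, and duality gives $1<p\le2$. ∎

## 7. Proofs of Theorems 1–3

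### 7.1. Facts from scattering theory

In the Schrödinger case put $H_0=-\Delta$ and $h(\lambda)=\lambda^2$. In the Dirac case write $H=\mathcal D$ and $H_0=\mathcal D_m$, and put $h(\lambda)=\kappa\sqrt{m^2+\lambda^2}$ with $\kappa=\pm1$.

We use the following known results. The wave operators exist and satisfy $W_\pm W_\pm^*=P_c$. For $\lambda>0$, the limits $(H-h(\lambda)\mp i0)^{-1}$ exist as operators from $\langle x\rangle^{-\sigma}L^2$ to $H^{1,-\sigma}$. Uniformly for $\lambda\ge\lambda_0>0$, they satisfy
$$\|(H-\lambda^2\mp i0)^{-1}f\|_{(\lambda)}\lesssim\|\langle x\rangle^\sigma f\|_2\qquad\text{(Schrödinger)},\tag{7.1}$$
$$\|\langle x\rangle^{-\sigma}(\mathcal D-h(\lambda)\mp i0)^{-1}f\|_2\lesssim\|\langle x\rangle^\sigma f\|_2\qquad\text{(Dirac)}.\tag{7.2}$$

For Schrödinger operators, see [Hö, Ch. XIV] for the short-range theory and [KT] for the absence of positive eigenvalues. For large $\lambda$, (7.1) is [EGS, Prop. 4.3] or [CCV, Cor. 1.3].

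For Dirac operators, see [GM, Thm. 1.6] for compact energy intervals and [EGG, Thm. 1.2 and §5] for large $\lambda$. Existence and completeness of the wave operators then follow from local smoothness [RS, §XIII.7].

### 7.2. Verification of (H1) and (H2)

In the Schrödinger case take $U=H+\Delta$. The inverse in (H1) is $1-(H-\lambda^2\mp i0)^{-1}U$, and it is bounded by (7.1). Condition (H2) is the regularity of zero.

In the Dirac case take $U(\lambda)=(\mathcal D_m+h(\lambda))\circ\mathcal V$. This lies in $\mathcal U$, with $d=\lambda^{-1}(h(\lambda)-\kappa m)\mathcal V$.

The operator $\mathcal R_0U$ equals $(\mathcal D_m-h\mp i0)^{-1}\mathcal V$, and either sign can be obtained by the choice of $\mathcal R_0$. The inverse in (H1) is $1-(\mathcal D-h\mp i0)^{-1}\mathcal V$. It is bounded by (7.2) and the elliptic estimate
$$\|\langle x\rangle^{-\sigma}\nabla u\|_2\lesssim\|\langle x\rangle^{-\sigma}\mathcal Du\|_2+\|\langle x\rangle^{-\sigma}u\|_2 .$$

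For (H2), note that $H_*=(\mathcal D_m+\kappa m)(\mathcal D-\kappa m)$. Suppose $H_*u=0$ with $u\in\dot H^1$. Then $(\mathcal D-\kappa m)u$ is harmonic and lies in $L^2+L^{2n/(n-2)}$, so it vanishes. Hence $u=0$ by assumption.

### 7.3. Identification of the wave operators

We treat $W_-$. The opposite boundary values give $W_+$. Choose $\mathcal R_0$ so that (5.4) reads
$$v_k=-(H_0-h-i0)^{-1}g_k,\qquad g_k=(H-H_0)(\zeta_ke_k-\zeta_{k+1}e_{k+1}).$$
The last bracket equals $v_k$ for large $|x|$. So $g_k(\cdot,\xi)\in\langle x\rangle^{-\sigma}L^2$, locally uniformly in $\xi$.

Let $\psi$ satisfy $\hat\psi\in C_c^\infty(\mathbb R^n\setminus0)$ and $H_0\psi=h(|D|)\psi$, and put $\psi_t=e^{-itH_0}\psi$. Summing the equations $(H_0-h)v_k=-g_k$ gives $(H-h)\,e\,\hat\psi(\xi)=0$. Hence $H\mathcal W\psi_t=\mathcal WH_0\psi_t$, and therefore
$$e^{-itH}\mathcal W\psi=\mathcal W\psi_t.\tag{7.3}$$

Nonstationary phase gives $\|\langle x\rangle^{-1-\varepsilon}\psi_t\|_2\lesssim\langle t\rangle^{-1-\varepsilon}$. By (5.1), for fixed $\mu$ the operators $\operatorname{Op}(e_k)\Pi_\mu$ and $\nabla\operatorname{Op}(e_k)\Pi_\mu$ are bounded on polynomially weighted $L^2$ spaces. So $\|\operatorname{Op}(g_k)\psi_t\|_2\lesssim\langle t\rangle^{-1-\varepsilon}$.

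Write $(H_0-h-i\eta)^{-1}=i\int_0^\infty e^{-is(H_0-h-i\eta)}ds$ and let $\eta\downarrow0$. This gives
$$\operatorname{Op}(v_k)\psi_t=-i\int_0^\infty e^{-isH_0}\operatorname{Op}(g_k)\psi_{t-s}\,ds,$$
which tends to $0$ in $L^2$ as $t\to-\infty$. By (5.1) its norm is also $O(2^{-\tau k})$, uniformly in $t$. Hence $(\mathcal W-1)\psi_t\to0$ as $t\to-\infty$. Together with (7.3), this gives $\mathcal W\psi=W_-\psi$.

In the Schrödinger case we conclude that $W_-=\mathcal W$. **Theorem 1(a)** now follows from Theorem 6.2.

In the Dirac case, $W_-=\sum_\kappa\mathcal W^\kappa\Lambda^\kappa$. Here $\mathcal W^\kappa$ is the operator constructed with the sign $\kappa$, and
$$\Lambda^\kappa=\tfrac12\big(1+\kappa\,\mathcal D_m(m^2-\Delta)^{-1/2}\big).$$
The $\Lambda^\kappa$ are Mikhlin multipliers, and they are smooth at the origin if $m>0$. This proves the boundedness statements of **Theorem 3**.

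Below, $W$ denotes either wave operator.

### 7.4. Klein–Gordon, wave and Dirac estimates

The classical stationary phase bounds are
$$\|e^{it\sqrt{m^2-\Delta}}\Pi^\circ_\mu\|_{L^1\to L^\infty}\lesssim|t|^{-n/2}\mu^{(n+2)/2}\qquad(m>0,\ \mu\ge1),$$
$$\|e^{it|D|}\Pi_\mu\|_{L^1\to L^\infty}\lesssim|t|^{-(n-1)/2}\mu^{(n+1)/2}\qquad(\mu\in2^{\mathbb Z}).$$
They remain true with a factor $\Lambda^\kappa$ inserted. So the free flows map the Besov spaces in (1.4) and (1.5) into $B^0_{\infty,1}\subset L^\infty$, with the stated decay.

By Theorem 6.2 and (1.2), we obtain (1.4) and (1.5). The Dirac estimates follow in the same way from
$$e^{-it\mathcal D}P_c=\sum_\kappa\mathcal W^\kappa e^{-i\kappa t\sqrt{m^2-\Delta}}\Lambda^\kappa(\mathcal W^\kappa)^*.$$
This completes the proof of **Theorem 3**.

For (1.6), split the free flow in (1.2) using $\chi(D)$. By Theorem 6.2, the low-frequency part is $O(\langle t\rangle^{-n/2})$ from $L^1$ to $L^\infty$. This suffices, since $\langle x\rangle^{-s}\in L^2$.

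At high frequency the group velocity is bounded below, so nonstationary phase gives
$$\|\langle x\rangle^{-s}e^{it\sqrt{m^2-\Delta}}(1-\chi(D))\langle x\rangle^{-s}\|_{L^2\to L^2}\lesssim\langle t\rangle^{-s}.$$
It remains to bound $\langle x\rangle^{-s}W'\langle x\rangle^s$ on $L^2$, where $W'=\sum_{\mu\ge1}W\Pi_\mu$. For $\mu\ge1$,
$$\big|\langle x\rangle^{-s}\langle y\rangle^s-1\big|\lesssim\mu^{-1}\big(1+\mu\big||x|-|y|\big|\big)^{s+1}.$$
By (5.1), the operator $\langle x\rangle^{-s}W'\langle x\rangle^s-W'$ is therefore a sum of terms of norm $O(\mu^{-1})$. This proves (1.6).

### 7.5. The Schrödinger estimate

Since $W$ need not be bounded on $L^\infty$, estimate (1.3) requires the shape of the kernels. With $\Pi'_\mu=\Pi_{\mu/2}+\Pi_\mu+\Pi_{2\mu}$, write
$$e^{-itH}P_c=\sum_\mu(W\Pi'_\mu)\,(e^{it\Delta}\Pi_\mu)\,(W\Pi'_\mu)^*.$$
The kernel of $W\Pi'_\mu$ is $\lesssim\Phi_{\infty,\mu}+\sum_k2^{-\tau k}\Phi_{k,\mu}$.

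By the free dispersive bound and nonstationary phase, the convolution kernel of $e^{it\Delta}\Pi_\mu$ at $z$ is
$$\lesssim|t|^{-n/2}\Big(\mathbf 1_{\{\mu|t|/2\le|z|\le8\mu|t|\}}+\min\big(\mu^2|t|,(\mu^2|t|)^{-1}\big)\Big).$$
The second term is summable in $\mu$, uniformly in $t$. So it suffices to show that $\sum_\mu I_\mu\lesssim1$, uniformly in $x,y,t$ and $0\le k,l\le\infty$, where
$$I_\mu=\iint_{\mu|t|/2\le|x'-y'|\le8\mu|t|}\Phi_{k,\mu}(x,x')\,\Phi_{l,\mu}(y,y')\,dx'dy'.$$

Put
$$\theta_\mu=\frac{\mu|t|}{\max\big(\omega_{k,\mu}(x),\omega_{l,\mu}(y)\big)}.$$
The widths $\omega$ decrease as $\mu$ increases, so $\theta_{2\mu}\ge2\theta_\mu$.

Integrate first in the variable with the larger width. By (6.1), $I_\mu\lesssim\min(1,\theta_\mu^{n-1})$.

For all but at most six values of $\mu$, we have $|x-y|\notin[\mu|t|/4,9\mu|t|]$. For such $\mu$, the inequality $|x-x'|+|y-y'|\ge\mu|t|/4$ holds on the domain of integration. The tail bound in (6.1) then gives $I_\mu\lesssim\theta_\mu^{-1}$.

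Hence
$$\sum_\mu I_\mu\lesssim1+\sum_\mu\min(\theta_\mu^{n-1},\theta_\mu^{-1})\lesssim1 .$$
This proves (1.3) and completes the proof of **Theorem 2**.

### 7.6. The endpoints

**Boundedness when $dA=0$.** Suppose first that $A=0$. Then $\tilde Q_k$ is multiplication by a function of $x$, so $|\langle\xi\rangle f_k|_N\lesssim2^{-\varepsilon k}$. Put $\nu=2^k\mu$ and apply Proposition 4.1 to the source $\langle\nu\rangle(\varphi_{\nu/2}+\varphi_\nu+\varphi_{2\nu})f_k$. We find that (5.1) improves by a factor $\langle\mu\rangle^{-1}$.

So $\sum_{\mu\ge2}(W-1)\Pi_\mu$ converges in norm on $L^1$ and on $L^\infty$. Theorem 6.2 covers the low frequencies.

If $dA=0$, then $A=\nabla\phi$ for a real $\phi$ that tends to $0$ at infinity. In that case $H=e^{i\phi}(-\Delta+V)e^{-i\phi}$, and zero is regular for $-\Delta+V$. The wave operators of $H$ are $e^{i\phi}$ times those of $-\Delta+V$, so they are bounded on $L^1$ and $L^\infty$.

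**Boundedness forces $dA=0$.** Suppose $W$ is bounded on $L^p$, where $p=1$ or $p=\infty$.

By (6.3) and (3.2), $|\partial_x^\alpha\partial_\xi^\beta a|\lesssim|\xi|^{-|\beta|}$ locally uniformly in $x$. So there are dyadic $\lambda_j\to\infty$ such that $a(x,\lambda_j\xi)$ converges in $C^\infty(\mathbb R^n\times(\mathbb R^n\setminus0))$ to a bounded function $a_\infty$. The equation for $a$ is $Ha+2\xi\cdot(-i\nabla-A)a=0$. In the limit,
$$\xi\cdot(\nabla_x-iA)\,a_\infty=0.\tag{7.4}$$

Fix $x_0$ and a Schwartz function $g$, and put $g_j(x)=g(\lambda_j(x-x_0))$. By dominated convergence,
$$(Wg_j)(x_0+z/\lambda_j)\to\big(a_\infty(x_0,D)g\big)(z)\qquad\text{for every }z .$$
By Fatou's lemma, $a_\infty(x_0,D)$ is bounded on $L^p$. Thus $a_\infty(x_0,\cdot)$ is the Fourier transform of a finite measure. In particular it has a limit $a_*(x_0)$ as $\xi\to0$.

Divide (7.4) by $|\xi|$ and let $\xi\to0$ along each ray. We get $\nabla a_*=iAa_*$ in distributions. So $a_*$ is smooth, $|a_*|$ is constant, and $a_*\,dA=0$.

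It remains to show that $a_*\ne0$. For $\mu\ge1$, Plancherel's theorem and (5.1) give
$$\mu^{-n/2}\big\|\varphi_\mu\,(a(x,\cdot)-1)\big\|_{L^2_\xi}\lesssim\sum_k2^{-\tau k}\langle2^{-k}x\rangle^{(1-n)/2}.$$
Take $\mu=\nu\lambda_j$ with $\nu$ dyadic. Let $j\to\infty$ and then $\nu\to0$. This bounds $|a_*(x)-1|$ by a constant times the right side, which tends to $0$ as $|x|\to\infty$. Hence $|a_*|=1$, and $dA=0$.

The statements for $W^*$ follow by duality. This proves **Theorem 1(b)**. ∎

## 8. Optimality of the decay exponents

**The exponent for $A$.** Let $A=\nabla\log\langle x\rangle\in S^{-1}$ and $V=0$. Then $H=\langle x\rangle^{i}(-\Delta)\langle x\rangle^{-i}$, and zero is regular. The free asymptotics give
$$e^{itH}e^{it\Delta}\psi=\langle x\rangle^i\,|2tD|^{-i}\psi+o(1)\qquad\text{in }L^2.$$
So the wave operators do not exist.

**The exponent for $V$.** Let $A=0$, $u=\langle x\rangle^{-\theta}$ with $\theta>0$ small, and $V=\Delta u/u\in S^{-2}$. Then $|V|\lesssim\theta\langle x\rangle^{-2}$, so $H\ge-\Delta/2$ by Hardy's inequality. Thus zero is regular and $P_c=1$.

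For $n/\theta<p<\infty$ we have $u\in W^{2,p}$ and $e^{-tH}u=u$. If $W$ and $W^*$ were both bounded on $L^p$, then $e^{-tH}=We^{t\Delta}W^*$ would tend to $0$ strongly on $L^p$ as $t\to\infty$. This is a contradiction.

## References

[Be] R. Beals, Characterization of pseudodifferential operators and applications, *Duke Math. J.* 44 (1977).

[BK] M. Beceanu, H.-K. Kwon, Decay estimates for Schrödinger's equation with magnetic potentials in three dimensions, arXiv:2411.11787.

[Bo] N. Boussaïd, Stable directions for small nonlinear Dirac standing waves, *Comm. Math. Phys.* 268 (2006).

[BS] M. Beceanu, W. Schlag, Structure formulas for wave operators, *Amer. J. Math.* 142 (2020).

[CCV] F. Cardoso, C. Cuevas, G. Vodev, High frequency resolvent estimates for perturbations by large long-range magnetic potentials and applications to dispersive estimates, *Ann. Henri Poincaré* 14 (2013); arXiv:1111.4839.

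[CMY] H. Cheng, C. Miao, X. Yao, Endpoint mapping properties of wave operators for Schrödinger operators in dimensions $n\ge3$, arXiv:2610.00869.

[DF] P. D'Ancona, L. Fanelli, Decay estimates for the wave and Dirac equations with a magnetic potential, *Comm. Pure Appl. Math.* 60 (2007).

[DGZ] P. D'Ancona, X. Gao, J. Zhang, $L^p$ bounds for wave operators with critical electromagnetic potentials, arXiv:2609.07464.

[DK] R. Donninger, J. Krieger, A vector field method on the distorted Fourier side and decay for wave equations with potentials, arXiv:1307.2392.

[EGG] M. B. Erdoğan, M. Goldberg, W. R. Green, Limiting absorption principle and Strichartz estimates for Dirac operators in two and higher dimensions, *Comm. Math. Phys.* 367 (2019); arXiv:1706.05257.

[EGS] M. B. Erdoğan, M. Goldberg, W. Schlag, Strichartz and smoothing estimates for Schrödinger operators with almost critical magnetic potentials in three and higher dimensions, *Forum Math.* 21 (2009).

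[FFFP] L. Fanelli, V. Felli, M. Fontelos, A. Primo, Time decay of scaling critical electromagnetic Schrödinger flows, *Comm. Math. Phys.* 324 (2013).

[FY] D. Finco, K. Yajima, The $L^p$ boundedness of wave operators for Schrödinger operators with threshold singularities II, arXiv:math-ph/0605036.

[G] W. R. Green, C. Lane, B. Lyons, S. Ravishankar, A. Shaw, The massless Dirac equation in three dimensions: dispersive estimates and zero energy obstructions, arXiv:2402.07675.

[GM] V. Georgescu, M. Măntoiu, On the spectral theory of singular Dirac type Hamiltonians, *J. Operator Theory* 46 (2001).

[GV] M. Goldberg, M. Visan, A counterexample to dispersive estimates for Schrödinger operators in higher dimensions, *Comm. Math. Phys.* 266 (2006).

[HMV] A. Hassell, R. Melrose, A. Vasy, Spectral and scattering theory for symbolic potentials of order zero, *Adv. Math.* 181 (2004).

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators II*, Springer, 1983.

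[JSS] J.-L. Journé, A. Soffer, C. D. Sogge, Decay estimates for Schrödinger operators, *Comm. Pure Appl. Math.* 44 (1991).

[KK] A. I. Komech, E. A. Kopylova, Weighted energy decay for magnetic Klein–Gordon equation, arXiv preprint, September 2013.

[Kl] S. Klainerman, Uniform decay estimates and the Lorentz invariance of the classical wave equation, *Comm. Pure Appl. Math.* 38 (1985).

[KT] H. Koch, D. Tataru, Carleman estimates and absence of embedded eigenvalues, *Comm. Math. Phys.* 267 (2006).

[RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics IV*, Academic Press, 1978.

[St] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.

[Ta] D. Tataru, Parametrices and dispersive estimates for Schrödinger operators with variable coefficients, *Amer. J. Math.* 130 (2008).

[Y] K. Yajima, The $W^{k,p}$-continuity of wave operators for Schrödinger operators, *J. Math. Soc. Japan* 47 (1995).
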